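# Uniform rectifiability, absolute continuity of elliptic measure, and the $N<S$ estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Lipschitz domain, the square function and the non-tangential maximal function of a harmonic function have comparable $L^p$ norms. One half of this comparison, "$S<N$", is known to characterize uniform rectifiability and, for general operators, the $A_\infty$ property of elliptic measure. We show that the other half, "$N<S$", does so as well. An unbounded Ahlfors-David regular set $E\subset\mathbb R^{n+1}$ of dimension $n\ge2$ is uniformly rectifiable if and only if $N<S$ holds for the functions that are harmonic off $E$, continuous across $E$, and vanish at infinity. No connectivity is assumed. On uniformly rectifiable sets the estimate holds for constant coefficient elliptic systems of every order. For an arbitrary real divergence form elliptic operator in a 1-sided chord-arc domain, the $N<S$ estimate in $L^2$ implies that elliptic measure is in $A_\infty$.

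## 1. Introduction

Let $\Omega\subset\mathbb R^{n+1}$ be a bounded Lipschitz domain, let $X_0\in\Omega$, and let $L=-\operatorname{div}(A\nabla)$ be a real elliptic operator with bounded measurable coefficients. If elliptic measure belongs to $A_\infty(\sigma)$, then for $0<p<\infty$ the solutions of $Lu=0$ obey two estimates:

$$\|Su\|_{L^p(\sigma)}\lesssim\|N_*u\|_{L^p(\sigma)}\qquad(S<N),\tag{1.1}$$

$$\|N_*(u-u(X_0))\|_{L^p(\sigma)}\lesssim\|Su\|_{L^p(\sigma)}\qquad(N<S).\tag{1.2}$$

For harmonic functions see [FS] in the half-space and [D] in Lipschitz domains. The general case is in [DJK]. Kenig, Koch, Pipher and Toro [KKPT] showed that the two estimates together, assumed in all Lipschitz subdomains, give back $A_\infty$. It later turned out that the first one suffices, in its endpoint form as a Carleson measure estimate [KKiPT], [CHMT]. The second has appeared to be the weaker of the two. For example, when the coefficients do not depend on the transversal variable, it holds in $L^2$ even for complex systems [AA], while the $A_\infty$ property for real non-symmetric equations required a separate and difficult argument [HKMP].

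The geometric theory shows the same imbalance. Harmonic measure on a uniformly rectifiable set can be singular [BJ], and its quantitative absolute continuity requires some connectivity [AHMMT]. Nevertheless, the Carleson measure estimate for bounded harmonic functions holds off every uniformly rectifiable set [HMM16], and characterizes such sets [GMT]. Hofmann, Martell and Mayboroda [HMM19] transferred (1.1) from Lipschitz domains to complements of uniformly rectifiable sets. They transferred (1.2) only as far as chord-arc domains, and pointed out the obstruction to going further: there is no natural place to put $X_0$, and a locally constant function is invisible to $S$.

The purpose of this paper is to show that $N<S$ carries the same information as $S<N$. The obstruction disappears if the solution is required to take the same boundary values from every side. The resulting estimate holds on all uniformly rectifiable sets, and on no other regular sets. To our knowledge, neither rectifiability nor absolute continuity has previously been deduced from $N<S$ alone. We first fix the terminology.

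**Definition 1.3 (ADR and UR).** A closed set $E\subset\mathbb R^{n+1}$ is *Ahlfors-David regular* (ADR) if $\sigma:=H^n|_E$ satisfies $\sigma(B(x,r))\approx r^n$ for $x\in E$ and $0<r<\operatorname{diam}E$. It is *uniformly rectifiable* (UR) if, in addition, a fixed proportion of each $E\cap B(x,r)$ is covered by the image of an $n$-dimensional ball of radius $r$ under a map with uniformly bounded Lipschitz constant.

**Definition 1.4 (Corkscrew condition, 1-sided CAD, CAD).** An open set $\Omega$ satisfies the *corkscrew condition* if $\Omega\cap B(x,r)$ contains a ball of radius $\gtrsim r$ whenever $x\in\partial\Omega$ and $0<r<\operatorname{diam}\partial\Omega$. It is a *1-sided chord-arc domain* (1-sided CAD) if, moreover, $\partial\Omega$ is ADR and $\Omega$ satisfies the Harnack chain condition. It is a *chord-arc domain* (CAD) if its exterior satisfies the corkscrew condition too.

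Throughout, $n\ge2$, the open set $\Omega\subset\mathbb R^{n+1}$ satisfies the corkscrew condition, $E=\partial\Omega$ is ADR, and either $\Omega$ is bounded or $E$ is unbounded. The complement of any unbounded ADR set is an example. We write $\delta=\operatorname{dist}(\cdot,E)$.

**Definition 1.5 ($N_*$, $S$, and CME).** Let $\Gamma(x)=\{Y\in\Omega:|Y-x|<(1+\kappa)\delta(Y)\}$, where $\kappa\ge5$ is so large that $\Gamma(x)$ contains corkscrew points at every scale. Set

$$N_*u(x)=\sup_{\Gamma(x)}|u|,\qquad Su(x)=\Big(\iint_{\Gamma(x)}|\nabla u|^2\,\delta^{1-n}\Big)^{1/2}.$$

The operator $L$ satisfies the *Carleson measure estimate* (CME) if every bounded solution obeys $\iint_{\Omega\cap B(x,r)}|\nabla u|^2\delta\lesssim r^n\|u\|_\infty^2$ for all $x\in E$ and $r>0$.

Let $C_0(\mathbb R^{n+1})$ denote the continuous functions that tend to zero at infinity. The main result is the following.

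**Theorem 1.6.** *Let $E\subset\mathbb R^{n+1}$ be an unbounded ADR set and let $\Omega=\mathbb R^{n+1}\setminus E$. The following are equivalent.*

1. *$E$ is uniformly rectifiable.*
2. *For every $1<p<\infty$, one has $\|N_*u\|_{L^p(E)}\le C_p\|Su\|_{L^p(E)}$ for all $u\in C_0(\mathbb R^{n+1})$ that are harmonic in $\Omega$.*
3. *The preceding estimate holds for $p=2$.*
4. *One has $\int_E|u|^2d\sigma\le C\iint_\Omega|\nabla u|^2\delta$ for all such $u$.*

The two directions are special cases of the next two theorems. The direct part uses neither the maximum principle nor any symmetry of the equation.

**Theorem 1.7.** *Let $E$ be an unbounded UR set. Let $\mathcal L=\sum_{|\gamma|=m}A_\gamma\partial^\gamma$ have constant complex matrix coefficients, and suppose that $A(\xi)=\sum A_\gamma\xi^\gamma$ is injective for every $\xi\in\mathbb R^{n+1}\setminus\{0\}$. If $u\in C_0(\mathbb R^{n+1})$ and $\mathcal Lu=0$ in $\mathbb R^{n+1}\setminus E$, then*

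$$\|N_*u\|_{L^p(E)}\le C\|Su\|_{L^p(E)},\qquad1<p<\infty,$$

*where $C$ depends only on $p$, $n$, $\kappa$, $\mathcal L$ and the UR constants.*

For the converse, let $\omega^X$ be the elliptic measure of $L$ in $\Omega$, and write $u_f(X)=\int f\,d\omega^X$.

**Theorem 1.8.** *Let $L=-\operatorname{div}(A\nabla)$, where $A$ is real, bounded, measurable and uniformly elliptic, but not necessarily symmetric. Suppose that every compactly supported Lipschitz function $f$ on $E$ satisfies*

$$\inf_{c\in\mathbb R}\int_E|f-c|^2d\sigma\le C_0\iint_\Omega|\nabla u_f|^2\delta.\tag{1.9}$$

*(a) If $L=-\Delta$, then CME holds and $E$ is uniformly rectifiable.*

*(b) If $\Omega$ is a 1-sided CAD and $L$ is arbitrary, then CME holds and $\omega\in A_\infty(\sigma)$.*

*The constants depend only on $C_0$, $n$, ellipticity and the geometric constants in the hypotheses.*

Since $|f-c|\le N_*(u_f-c)$ and $\|Su\|_{L^2(E)}^2\approx\iint|\nabla u|^2\delta$, the $N<S$ estimate in $L^2$ implies (1.9). In particular, on a Lipschitz domain, (1.2) with $p=2$ is by itself equivalent to $A_\infty$. Also, the $A_\infty$ theorem of [HKMP] becomes a consequence of the estimate in [AA]. These applications are in Section 6. Theorem 1.7 complements the chord-arc result of [HMM19] and does not contain it, because there $u$ is given on one side only and $p\le1$ is allowed.

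Here is the idea behind Theorem 1.8. Stop each time the density of elliptic measure with respect to $\sigma$ drops by a fixed factor, and let $f$ count the stops. From the point of view of elliptic measure the stops are rare, so $u_f$ oscillates boundedly between consecutive ones. Between stops, elliptic measure dominates $\sigma$, and a Carleson estimate is available. If a $\sigma$-typical point undergoes $\mathfrak m$ stops, then $f$ has size $\mathfrak m$ while $Su_f$ has size $\sqrt{\mathfrak m}$. Thus (1.9) bounds $\mathfrak m$.

Several ingredients come from earlier work. Boundary data built from nested sets of small elliptic measure appear in [KKPT], [KKiPT] and [GMT], and logarithmic data appear in [DKP]. The former are designed to make the square function large, whereas ours make it small. Stopping on the density of elliptic measure without connectivity follows [GMT] and [CHM]. Bounding Riesz transforms by means of the Green function is a device of [AHM+] and [GMT], and replacing a set by a nicer one below the stopping scale is in the spirit of [DS1] and [AV]. Section 3 adapts the familiar integration by parts against the distance to the boundary, as in [DKPV] and [KP].

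## 2. Preliminaries

We use the following notation.

- Implicit constants depend only on the parameters listed in the theorem being proved.
- $\Delta(x,r)=E\cap B(x,r)$. The Hardy-Littlewood maximal operator on $E$ is $M$, and $M_qg=M(|g|^q)^{1/q}$.
- $\mathcal P\mu$ is the Newtonian potential of $\mu$, so that $-\Delta\mathcal P\mu=\mu$.
- $\mathbb D$ is the grid of dyadic cubes on $E$ from [DS1], [Ch]. A cube $Q$ of length $\ell(Q)$ contains $\Delta(x_Q,c\ell(Q))$ and is contained in $B_Q:=B(x_Q,C_1\ell(Q))$. Cubes are labelled by their generation, so $Q\subset R$ entails $\ell(Q)\le\ell(R)$.

Cubes have thin boundaries: the points of $Q$ within distance $t\ell(Q)$ of $E\setminus Q$ have measure $\lesssim t^a\sigma(Q)$, for some $a>0$. Apply this to a cube $R$ and to the nearby cubes of the same length, and sum over scales. For every $K\ge1$ we obtain

$$\sum\big\{\sigma(Q):\ \ell(Q)\le\ell(R),\ KB_Q\text{ meets both }R\text{ and }E\setminus R\big\}\lesssim_K\sigma(R).\tag{2.1}$$

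Define Whitney regions and their energies by

$$U_Q^K=\{X\in\Omega:\ \delta(X)\ge\ell(Q)/K,\ \operatorname{dist}(X,Q)\le K\ell(Q)\},\qquad e_Q(u)=\iint_{U_Q}|\nabla u|^2\delta.\tag{2.2}$$

Here $U_Q=U_Q^{K_0}$, with $K_0$ fixed so that these regions cover $\Omega$. They have bounded overlap. For a solution $u$, Caccioppoli's inequality gives

$$e_Q(u)\lesssim\sigma(Q)\,\inf_c\ \sup_{U_Q^{2K_0}}|u-c|^2.\tag{2.3}$$

To prove CME it is enough to show that $\sum_{Q\subset R}e_Q(u)\lesssim\sigma(R)\|u\|^2_\infty$ for all cubes $R$ that are small compared with $\operatorname{diam}E$.

Next we collect the potential theory that we need. Let $G(Y,X)$ be the Green function of $L$.

**Lemma 2.4.** *There is $\alpha\in(0,1)$ such that the following hold for $x\in E$ and $0<r\lesssim\operatorname{diam}E$.*

*(a) If $v$ is a solution in $\Omega\cap B(x,r)$ with $|v|\le1$ that vanishes continuously on $\Delta(x,r)$, then $|v(X)|\lesssim(|X-x|/r)^\alpha$. Each $\omega^X$ is a probability measure, and $\omega^X(E\setminus B(x,r))\lesssim(|X-x|/r)^\alpha$. We fix $\Lambda\ge4$ such that $\omega^X(B(x,\Lambda r))\ge\frac12$ whenever $|X-x|\le2r$.*

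*(b) $\omega^X(B(x,r))\lesssim(r/|X-x|)^{n-1+\alpha}$.*

*(c) $G(Y,X)\lesssim r^{1-n}\omega^Y(B(x,\Lambda r))$ for $X\in B(x,r)$ and $Y\notin B(x,2r)$.*

*(d) If $\Omega$ is a 1-sided CAD, then $\omega^Y(Q)\lesssim\ell(Q)^{n-1}G(Y,X)$ for $X\in U_Q$ and $Y\notin CB_Q$, with $C$ large.*

*(e) If $L=-\Delta$ and $G(Y,\cdot)$ is extended by zero, then $\Delta G(Y,\cdot)=\omega^Y$ in $\mathbb R^{n+1}\setminus\{Y\}$.*

*(f) If $u$ and $H$ are solutions in $\Omega$ and $u^2\le H$, then $\iint_\Omega G(Y,X)|\nabla u(X)|^2dX\lesssim H(Y)$.*

These facts are standard; see [CFMS], [K], and, in the present generality, the preliminary sections of [HLMN], [CHM] and [CHMT]. For (b), combine $\omega^X(B(x,r))\lesssim r^{n-1}\sup_{B(x,2r)}G(X,\cdot)$, valid for $|X-x|\ge4r$, with $G(X,Z)\lesssim|X-Z|^{1-n}$ and with (a) for the adjoint. For (f), note that $H-u^2$ is a non-negative supersolution with $L(H-u^2)=2A\nabla u\cdot\nabla u$, so it dominates the Green potential of that function. By (a) and (b), if $f$ is continuous with compact support, then $u_f$ is continuous on $\overline\Omega$ and tends to zero at infinity.

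Write $\mathcal AV(x)=\big(\iint_{\Gamma(x)}|V|^2\delta^{-n-1}\big)^{1/2}$. Changing the aperture changes the $L^p$ norms of $N_*$, $S$ and $\mathcal A$ only by a constant factor [HMM19, Section 2].

**Lemma 2.5.** *If $b^2\,dY/\delta$ is a Carleson measure and $2<s<\infty$, then $\|\mathcal A(bV)\|_{L^s(E)}\lesssim\|N_*V\|_{L^s(E)}$.*

*Proof.* For $h\ge0$, Fubini's theorem and Carleson's inequality give $\int\mathcal A(bV)^2h\,d\sigma\lesssim\int(N_*V)^2Mh\,d\sigma$. Take $h\in L^{(s/2)'}$ and use the maximal theorem. ∎

Finally, we state the deep results on which we rely. All of them are quantitative.

**Theorem 2.6.**

*(a) [DS1] Let $\beta_2(x,r)^2=\inf_\Pi r^{-n-2}\int_{\Delta(x,r)}\operatorname{dist}(y,\Pi)^2d\sigma(y)$, the infimum being over hyperplanes. If $E$ is UR, then $\beta_2(x,r)^2\,d\sigma(x)\,dr/r$ is a Carleson measure.*

*(b) [HMM19, Section 7.1 and Appendix A] If $E$ is UR, $\Omega=\mathbb R^{n+1}\setminus E$, $1<s<\infty$ and $V=\nabla\mathcal P(g\sigma)$, then $\|SV\|_{L^s(E)}\lesssim\|N_*V\|_{L^s(E)}\lesssim\|g\|_{L^s(E)}$.*

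*(c) [HMM16] The Laplacian satisfies CME in the complement of any UR set, bounded or not.*

*(d) [GMT] If the Laplacian satisfies CME in $\Omega$, then $E$ is UR.*

*(e) [NTV] If $\nu$ is an $n$-dimensional ADR measure in $\mathbb R^{n+1}$ whose Riesz transform is bounded on $L^2(\nu)$, then $\operatorname{supp}\nu$ is UR.*

*(f) [CHMT] In a 1-sided CAD, $L$ satisfies CME if and only if $\omega\in A_\infty(\sigma)$.*

## 3. From uniform rectifiability to $N<S$ estimates

In this section $E$ and $\mathcal L$ are as in Theorem 1.7, and $\Omega=\mathbb R^{n+1}\setminus E$. We begin with an integration by parts. It uses distances to approximating planes, and the point is that they need not be comparable to $\delta$, or even have a fixed sign.

**Lemma 3.1.** *There is a bounded function $\beta\ge0$ on $\Omega$ such that $\beta^2dY/\delta$ is a Carleson measure and the following holds. If $\mathcal LF=0$ in $\Omega$ and $V\in C_c^\infty(\Omega)$, then*

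$$\Big|\iint F\cdot V\Big|\lesssim\iint|F|\,\mathcal HV,\qquad\text{where}\quad\mathcal HV:=\beta|V|+\sum_{j=1}^m\delta^j|\nabla^jV|.$$

*Proof.* Let $\{\varphi_I\}$ be a smooth partition of unity subordinate to slight dilates of the Whitney cubes $I$ of $\Omega$. Let $x_I\in E$ be nearest to $I$, and choose a plane realizing $\beta_2(x_I,\ell(I))$. Let $\mathbf n_I$ be its unit normal and $t_I$ the signed distance to it. Then $|t_I|\lesssim\ell(I)$ on $2I$.

Put $\beta=\beta_I:=\beta_2(x_I,C\ell(I))$ on $I$, with $C$ large. The Carleson condition follows from Theorem 2.6(a). Two planes that both approximate a ball of an ADR set are correspondingly close to each other [DS1, Section 5]. Hence, if $J$ touches $I$, then for a suitable choice of orientation

$$|\mathbf n_I-\mathbf n_J|+\ell(I)^{-1}\sup_{2I}|t_I-t_J|\lesssim\beta_I.$$

The matrix $A(\xi)^T$ has the right inverse $B(\xi)=\overline{A(\xi)}\,\big(A(\xi)^T\overline{A(\xi)}\big)^{-1}$. It is smooth on the unit sphere, and $B(-\xi)=(-1)^mB(\xi)$. Set

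$$T_I=\frac{(-1)^m}{m!}\,t_I^m\,B(\mathbf n_I),\qquad T=\sum_I\varphi_IT_I.$$

Then $T_I$ does not depend on the orientation. The transpose $\mathcal L^t=(-1)^m\sum A_\gamma^T\partial^\gamma$ satisfies $\mathcal L^tT_I=\mathrm{Id}$. On $I$ we have $T=T_I+\sum_J\varphi_J(T_J-T_I)$, and therefore

$$|\mathcal L^tT-\mathrm{Id}|\lesssim\beta,\qquad|\nabla^jT|\lesssim\delta^{m-j}\quad(0\le j\le m).$$

By the Leibniz rule, $|\mathcal L^t(TV)-V|\lesssim\mathcal HV$. Since $\iint F\cdot\mathcal L^t(TV)=0$, the lemma follows. ∎

The next estimate takes the place of Harnack chains.

**Proposition 3.2.** *Let $1<q<2$. Let $u$ be bounded and continuous on $\mathbb R^{n+1}$, with $\mathcal Lu=0$ in $\Omega$. If $x\in E$, $X\in\Gamma(x)$ and $\Delta=\Delta(x,\delta(X))$, then*

$$\frac1{\sigma(\Delta)}\int_\Delta|u-u(X)|\,d\sigma\lesssim M_q(Su)(x).$$

*Proof.* Write $r=\delta(X)$. Let $\psi\ge0$ be a standard bump of integral one, supported in $B(X,r/4)$. By interior estimates,

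$$\Big|u(X)-\iint u\psi\Big|\lesssim\Big(r^{1-n}\iint_{B(X,r/2)}|\nabla u|^2\Big)^{1/2}\lesssim M_q(Su)(x).$$

The last step holds because $B(X,r/2)\subset\Gamma(y)$ for all $y$ in a surface ball of radius $r$ near $x$.

Let $g$ be a vector function supported in $\Delta$ with $|g|\le1/\sigma(\Delta)$, and put $\mu=g\sigma-(\int g\,d\sigma)\psi\,dY$. It suffices to show that $|\int u\cdot d\mu|\lesssim M_q(Su)(x)$. Let $V=\nabla\mathcal P\mu$, and write $V=V_1+V_2$ according to the two parts of $\mu$.

Choose a smooth cutoff $\chi_s$, equal to $0$ where $\delta\le s$ and to $1$ where $\delta\ge4s$, with $|\nabla^j\chi_s|\lesssim s^{-j}$. Choose a standard cutoff $\zeta_R$, equal to $1$ on $B(x,R)$ and supported in $B(x,2R)$. For $s\ll r\ll R$ let $V'=\chi_s\zeta_RV$. We claim that

$$\lim_{R\to\infty}\lim_{s\to0}\iint\nabla u\cdot V'=\int u\cdot d\mu.\tag{3.3}$$

Indeed, $\operatorname{div}((1-\chi_s)V)=-g\sigma-\nabla\chi_s\cdot V$, and $(1-\chi_s)V\to0$ in $L^1_{\rm loc}$. So $-\nabla\chi_s\cdot V\to g\sigma$ as distributions. These measures have locally bounded mass, uniformly in $s$, because $N_*V$ is locally integrable. Hence the convergence also holds against the continuous function $u\zeta_R$. Integrating by parts in $\Omega$, we find that the inner limit in (3.3) equals

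$$\int u\cdot d\mu-\iint u\cdot(\nabla\zeta_R\cdot V).$$

As $\mu$ has total mass zero, $|V(Y)|\lesssim r|Y-x|^{-n-1}$ far from $x$. The last term is thus $O(\|u\|_\infty r/R)$, which proves (3.3).

Each $\partial_iu$ solves the system, so Lemma 3.1 bounds the integral in (3.3) by $\iint|\nabla u|\,\mathcal HV'$. Let $D_0=B(x,Cr)$ with $C$ large, and let $D_i=2^iD_0\setminus2^{i-1}D_0$ for $i\ge1$. We show that, uniformly in $s$ and $R$,

$$\|\mathcal A(1_{D_i}\mathcal HV')\|_{L^{q'}(E)}\lesssim2^{-i}(2^ir)^{-n/q}.\tag{3.4}$$

For $i\ge1$ we have $|\nabla^jV|\lesssim2^{-i}(2^ir)^{-n-j}$ on $D_i$. Thus on $D_i$

$$\mathcal HV'\lesssim2^{-i}(2^ir)^{-n}\,b,\qquad b:=1_{D_i}\Big(\beta+1_{\{s\le\delta\le4s\}}+\frac\delta{2^ir}\Big).$$

The measure $b^2dY/\delta$ is Carleson, so Lemma 2.5, applied to the function $1_{D_i}$, gives (3.4). The same argument handles $V_2$ on $D_0$. The contribution of $V_1$ to $\mathcal HV'$ on $D_0$ is at most a multiple of

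$$\big(\beta+1_{\{s\le\delta\le4s\}}\big)|V_1|+\sum_{j=1}^m\delta^j|\nabla^jV_1|.$$

By Lemma 2.5, interior estimates for the harmonic function $V_1$, and Theorem 2.6(b), this contributes $\lesssim\|g\|_{L^{q'}}\lesssim r^{-n/q}$. So (3.4) holds.

The function in (3.4) is supported in $\Delta(x,C2^ir)$. By Fubini's theorem and the Cauchy-Schwarz and Hölder inequalities,

$$\iint|\nabla u|\,\mathcal HV'\lesssim\sum_{i\ge0}\int_ESu\;\mathcal A(1_{D_i}\mathcal HV')\,d\sigma\lesssim\sum_{i\ge0}2^{-i}M_q(Su)(x).\qquad∎$$

*Proof of Theorem 1.7.* Let $f=u|_E$ and $1<q<\min(p,2)$. Proposition 3.2 gives

$$N_*u\lesssim Mf+M_q(Su),\qquad f^\#\lesssim M_q(Su),$$

where $f^\#$ is the dyadic sharp function. Let $f_Q$ be the mean of $f$ on $Q$. The local Fefferman-Stein inequality, summed over the cubes of length $2^k$, yields

$$\sum_{\ell(Q)=2^k}\int_Q|f-f_Q|^pd\sigma\lesssim\|f^\#\|_{L^p}^p\lesssim\|Su\|_{L^p}^p.$$

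Since $f$ vanishes at infinity, these means tend to zero uniformly as $k\to\infty$. By Fatou's lemma, $\|f\|_{L^p}\lesssim\|Su\|_{L^p}$. The maximal theorem finishes the proof. ∎

## 4. Carleson estimates where elliptic measure is non-degenerate

We now prepare for Theorem 1.8. The hypothesis (1.9) is not used in this section.

### 4.1. The stopping time

For $Q\in\mathbb D$, let $\mathcal W(Q)$ be the family of maximal cubes $P\subset Q$ such that $\ell(P)\le\ell(Q)/2$ and $E\cap2\Lambda B_P\subset Q$. If $P\in\mathcal W(Q)$ and $x\in E\cap\Lambda B_P$, then maximality gives $\ell(P)\approx\min\{\ell(Q),\operatorname{dist}(x,E\setminus Q)\}$. Hence, for some constant $N_0$,

$$\sum_{P\in\mathcal W(Q)}1_{E\cap\Lambda B_P}\le N_0\,1_Q.\tag{4.1}$$

Also, by (2.1),

$$\sum\big\{\sigma(Q'):\ Q'\subset Q,\ Q'\text{ lies in no }P\in\mathcal W(Q)\big\}\lesssim\sigma(Q).\tag{4.2}$$

Without connectivity, we must use all the poles near a cube at once. Let $\eta,\varepsilon>0$ be small. For $P\in\mathbb D$ consider the set $\{Y\in\Omega\cap\partial(2B_P):\delta(Y)\ge\eta\ell(P)\}$. Choose a subset $\mathcal Y_P$, with at most $C_\eta$ elements, such that each $Y$ in the set is within $\delta(Y)/4$ of a point of $\mathcal Y_P$. Define

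$$\mu_P=\sigma(P)\sum_{Y\in\mathcal Y_P}\omega^Y,\qquad G_P=\sigma(P)\sum_{Y\in\mathcal Y_P}G(Y,\cdot).$$

Let $\mathcal F(P)$ be the family of maximal cubes $Q\subset P$ with $\mu_P(Q)\le\varepsilon\sigma(Q)$, and let $O_P$ be their union. It may happen that $\mathcal F(P)=\{P\}$.

**Lemma 4.3.** *If $\eta$ and $\varepsilon$ are small enough, then*

$$\omega^X(O_P)\le\frac1{2N_0}\,\omega^X(\Lambda B_P)\qquad\text{for all }X\in\Omega\setminus2B_P.$$

*Proof.* Let $Y\in\Omega\cap\partial(2B_P)$. If $\delta(Y)<\eta\ell(P)$, then $\omega^Y(P)\lesssim\eta^\alpha$ by Lemma 2.4(a). Otherwise, Harnack's inequality gives $\omega^Y(O_P)\lesssim\mu_P(O_P)/\sigma(P)\le\varepsilon$. Since $\omega^Y(\Lambda B_P)\ge\frac12$, in both cases

$$\omega^Y(O_P)\le C(\eta^\alpha+\varepsilon)\,\omega^Y(\Lambda B_P),$$

with $C$ independent of $\eta$ and $\varepsilon$. The maximum principle extends this to $\Omega\setminus2B_P$. ∎

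From now on $\eta$ and $\varepsilon$ are fixed. Given $k\in\mathbb Z$, let $\mathcal T(P)$ be the finite, possibly empty, family of cubes $Q\subset P$ with $\ell(Q)\ge2^{-k}$ that lie in no member of $\mathcal F(P)$.

**Proposition 4.4.** *Assume that $L=-\Delta$, or that $\Omega$ is a 1-sided CAD. There is $K\ge2K_0$ with the following property. Let $u$ and $H$ be solutions in $\Omega$ such that $u^2\le H$, and such that $H\le1$ on $U_Q^K$ for every $Q\in\mathcal T(P)$. Then, uniformly in $k$,*

$$\sum_{Q\in\mathcal T(P)}e_Q(u)\lesssim\sigma(P).$$

By (2.3), $e_Q(u)\lesssim\sigma(Q)$ for each $Q\in\mathcal T(P)$. In the proof we may therefore discard any family of cubes whose measures sum to $O(\sigma(P))$. We may also assume that $P\in\mathcal T(P)$.

### 4.2. Proof of Proposition 4.4: the case of a 1-sided CAD

Discard the first few generations, so that Lemma 2.4(d) applies to every pole in $\mathcal Y_P$. For the remaining $Q\in\mathcal T(P)$ and for $X\in U_Q$,

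$$G_P(X)\gtrsim\ell(Q)^{1-n}\mu_P(Q)\ge\varepsilon\,\ell(Q)^{1-n}\sigma(Q)\gtrsim\delta(X).$$

Take $K$ so large that $\mathcal Y_P\subset U_P^K$. By Lemma 2.4(f), the sum over these cubes is at most a multiple of

$$\iint G_P|\nabla u|^2\lesssim\sigma(P)\sum_{Y\in\mathcal Y_P}H(Y)\lesssim\sigma(P).\qquad∎$$

### 4.3. Proof of Proposition 4.4: the case of the Laplacian

Now $G_P$ may be very small on some components of $U_Q$, and the preceding argument fails. We show instead that, at the scales in $\mathcal T(P)$, the set $E$ can be replaced by UR sets.

*Step 1: regimes of constant density.* Let $\theta(Q)=\mu_P(Q)/\sigma(Q)$. Given a top cube $R\in\mathcal T(P)$, initially $R=P$, its stopping cubes are the maximal $Q\subset R$ such that $Q\notin\mathcal T(P)$ or $\theta(Q)/\theta(R)\notin(\frac12,2)$. They partition $R$. Let $\mathcal R(R)$ consist of the subcubes of $R$ that lie in no stopping cube. The stopping cubes that belong to $\mathcal T(P)$ become new top cubes. In this way the families $\mathcal R(R)$ partition $\mathcal T(P)$.

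Summing over the stopping cubes of $R$, we have $\sum\sigma(Q)\theta(Q)=\sigma(R)\theta(R)$. Consequently

$$\sigma(R)\sqrt{\theta(R)}-\sum\sigma(Q)\sqrt{\theta(Q)}=\sum\sigma(Q)\,\frac{\big(\sqrt{\theta(Q)}-\sqrt{\theta(R)}\big)^2}{2\sqrt{\theta(R)}}.$$

Each new top cube $Q$ contributes at least $c\sqrt\varepsilon\,\sigma(Q)$ to the right side. When we sum over $R$, the left side telescopes to at most $\sigma(P)\sqrt{\theta(P)}\lesssim\sigma(P)$. So the top cubes satisfy $\sum\sigma(R)\lesssim\sigma(P)$.

Let $K_2$ be a large constant, chosen in Step 2. Say that $Q'$ is *close* to $Q$ if $K_2^{-1}\le\ell(Q')/\ell(Q)\le K_2$ and $\operatorname{dist}(Q,Q')\le K_2\ell(Q)$. Call $Q\in\mathcal R(R)$ *deep* if every cube close to $Q$ belongs to $\mathcal R(R)$. If $Q$ is not deep, then for some $R'$, which is either $R$ or one of its stopping cubes, one of the following holds:

- $\ell(Q)\approx\ell(R')$ and $\operatorname{dist}(Q,R')\lesssim\ell(R')$;
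- $\ell(Q)\le\ell(R')$, and $CK_2B_Q$ meets both $R'$ and $E\setminus R'$.

By (2.1), the measures of the cubes of $\mathcal R(R)$ that are not deep sum to $O(\sigma(R))$. We discard these cubes.

The deep cubes split into families $\mathbf S$, each having a largest cube whose parent is not deep, and containing all cubes between that one and any of its members. The measures of these largest cubes sum to $O(\sigma(P))$. Fix such a family $\mathbf S$, and from now on let $R$ denote its largest cube. It remains to prove

$$\sum_{Q\in\mathbf S}e_Q(u)\lesssim\sigma(R).\tag{4.5}$$

Divide $\mu_P$ and $G_P$ by the same positive constant to obtain $\mu$ and $\mathsf G$ such that $\mu(Q')\approx\sigma(Q')$ for every cube $Q'$ close to a member of $\mathbf S$. Extend $\mathsf G$ by zero outside $\Omega$.

*Step 2: an approximating set.* Let $B^*=B(x_R,\rho)$, where $\rho=K_1\ell(R)$ and $K_1$ is such that $U_Q\cup Q\subset\frac12B^*$ for all $Q\subset R$. The function

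$$d(X)=\min_{Q\in\mathbf S}\big(\ell(Q)+\operatorname{dist}(X,Q)\big)$$

is 1-Lipschitz and bounded below by a positive number. Let $\tau>0$ be small, depending on $K_0$, $\Lambda$ and the corkscrew constant. If $K_2$ is large in terms of $\tau$ and $K_1$, then

$$\mu(B(x,r))\approx r^n\qquad\text{for }x\in E\cap4B^*,\quad\tau^2d(x)\le r\le\rho/\tau.\tag{4.6}$$

Indeed, the cubes of length comparable to $r$ that meet $B(x,r)$ are close to a suitable ancestor, in $\mathbf S$, of the cube realizing $d(x)$. Since $R$ is deep, $\ell(R)\lesssim\ell(P)/K_2$, so we may also assume that the poles $\mathcal Y_P$ lie outside $\tau^{-1}B^*$. Then Lemma 2.4(c) and (4.6) give

$$\sup_{B(x,r)}\mathsf G\lesssim r\qquad\text{for }x\in E\cap4B^*,\quad\tau^2d(x)\le r\le4\rho.\tag{4.7}$$

By Vitali's lemma, $E\cap3B^*$ is covered by finitely many balls $B_i=B(x_i,r_i)$, centered in that set, with $r_i=\tau d(x_i)$ and with the balls $\frac15B_i$ disjoint. If $10B_i$ meets $10B_l$, then $r_i\approx r_l$. So each $10B_i$ meets boundedly many others. Put

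$$W=\bigcup_iB_i,\qquad\mu'=\mu|_W,\qquad\mu_i=\frac{1_{B_i}}{\sum_l1_{B_l}}\,\mu'.$$

By (4.6), $\mu_i$ has mass $\approx r_i^n$. Let $\nu_i$ be the measure obtained by sweeping $\mu_i$ onto the sphere $\partial(2B_i)$ with the Poisson kernel of $2B_i$. Its density is $\approx1$ and is smooth at scale $r_i$. Hence

$$\mathcal P\nu_i=\mathcal P\mu_i\ \text{ outside }2B_i,\qquad|\nabla\mathcal P\nu_i|\lesssim1\ \text{ off }\partial(2B_i).\tag{4.8}$$

Let $\nu=\sum\nu_i$ and $E_0=\bigcup\partial(2B_i)$. Then $\nu\approx H^n|_{E_0}$ and $\operatorname{diam}E_0\approx\rho$.

The measure $\nu$ is ADR. To see this, let $X\in\partial(2B_i)$ and $r\le\rho$. If $r\lesssim r_i$, the ball $B(X,r)$ meets boundedly many spheres, all of radius $\gtrsim r$, and the claim is clear. This covers the case $x_i\notin2B^*$, where $r_i\approx\rho$. If $x_i\in2B^*$ and $r\gg r_i$, every sphere meeting $B(X,r)$ has radius $\lesssim r$, and the disjointness of the balls $\frac15B_l$ gives $\nu(B(X,r))\lesssim\sigma(B(x_i,Cr))$. Moreover, the balls $B_l$ that meet $\Delta(x_i,r/4)$ cover it and have $\overline{2B_l}\subset B(X,r)$. So $\nu(B(X,r))\gtrsim r^n$.

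*Step 3: $E_0$ is UR.* By Lemma 2.4(e), the function $h=\mathsf G+\mathcal P\mu'$ is harmonic in $3B^*$. By (4.6) and (4.7), the mean of $|h|$ there is $\lesssim\rho$. Thus $|\nabla h|\lesssim1$ in $2B^*$. Let $c>0$ be a small constant depending on the corkscrew constant, and assume $\tau\le c$. We claim that

$$|\nabla\mathcal P\mu'(Z)|\lesssim1\qquad\text{whenever }\operatorname{dist}(Z,E\cap W)\ge c\tau d(Z).\tag{4.9}$$

If $Z\notin\frac32B^*$, then $d(Z)\ge\rho$, and (4.9) holds because $\mu'$ has mass $\lesssim\rho^n$. If $Z\in\frac32B^*$, then $\operatorname{dist}(Z,E\cap W)=\delta(Z)$. In $B(Z,\delta(Z))$ the function $\mathsf G$ is harmonic, and it is $\lesssim\delta(Z)$ by (4.7). Therefore $\nabla\mathcal P\mu'(Z)=\nabla h(Z)-\nabla\mathsf G(Z)$ is bounded.

Next we show that $|\nabla\mathcal P\nu|\lesssim1$ off $E_0$. Outside $\bigcup3B_i$ this follows from (4.8) and (4.9). Suppose that $X\in3B_l\setminus E_0$, and let $Z\in B_l$ be a corkscrew point. Let $\mathcal I$ be the set of indices $i$ such that $3B_i$ meets $4B_l$; it has bounded cardinality. The measure $\mu''=\sum_{i\notin\mathcal I}\mu_i$ vanishes on $4B_l$, and $\mu''(B(x_l,r))\lesssim r^n$ for $r\ge r_l$. Hence

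$$|\nabla\mathcal P\mu''(X)-\nabla\mathcal P\mu''(Z)|\lesssim r_l\int|y-x_l|^{-n-1}d\mu''(y)\lesssim1.$$

Using (4.8), and then (4.9), we get

$$\nabla\mathcal P\nu(X)=\sum_{i\in\mathcal I}\nabla\mathcal P\nu_i(X)+\nabla\mathcal P\mu'(Z)-\sum_{i\in\mathcal I}\nabla\mathcal P\mu_i(Z)+O(1)=O(1).$$

Convolve $\nabla\mathcal P\nu$ with a radial bump of radius $t$. Since $\nu$ is ADR, the result differs by $O(1)$ from a fixed multiple of the Riesz transform of $\nu$ truncated at $t$. The truncated Riesz transforms of $\nu$ are therefore uniformly bounded functions. The kernel is antisymmetric, so the $T1$ theorem shows that the Riesz transform is bounded on $L^2(\nu)$. By Theorem 2.6(e), $E_0$ is UR. So is $E'=E_0\cup\partial B^*$, with uniform constants.

*Step 4: conclusion.* Let $\Omega'=(\Omega\cap B^*)\setminus\bigcup\overline{2B_i}$. Its boundary lies in $E'$, so $v=u1_{\Omega'}$ is harmonic off $E'$.

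We check that $|v|\le1$. If $X\in\Omega'$, a point of $E$ nearest to $X$ lies in some $B_i$. Thus $\delta(X)\ge r_i$, and so $d(X)\lesssim\delta(X)/\tau$. Among the cubes of $\mathbf S$ that contain the one realizing $d(X)$, let $Q$ be the largest with $\ell(Q)\le d(X)$. Then $\operatorname{dist}(X,Q)\le d(X)\lesssim K_1\ell(Q)$. So $X\in U_Q^K$ for some $K=K(\tau,K_1)$, and $|u(X)|\le1$.

Now let $Q\in\mathbf S$ and $X\in U_Q$. Then $d(X)\le K_0(K_0+1)\delta(X)$. Since $|X-x_i|\ge\delta(X)$ and $\tau$ is small,

$$r_i\le\tau\big(d(X)+|X-x_i|\big)\le\tfrac14|X-x_i|\qquad\text{for every }i.$$

Hence $X\in\Omega'$ and $\operatorname{dist}(X,E')\ge\delta(X)/2$. By Theorem 2.6(c),

$$\sum_{Q\in\mathbf S}e_Q(u)\lesssim\iint_{B^*\setminus E'}|\nabla v|^2\operatorname{dist}(\cdot,E')\lesssim\rho^n\approx\sigma(R).$$

This is (4.5). ∎

## 5. From $N<S$ estimates to Carleson measure estimates

In this section we prove Theorem 1.8. Fix a cube $P_0$ with $\sigma(E\setminus P_0)\ge\sigma(P_0)$. Any cube that is small compared with $\operatorname{diam}E$ has this property. Fix also $k$ with $2^{-k}\le\ell(P_0)$. No constant below depends on $P_0$ or $k$.

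### 5.1. Generations

Let $\mathcal G_1$ consist of the cubes of $\mathcal W(P_0)$ of length at least $2^{-k}$. Inductively, set

$$\mathcal G_{j+1}=\big\{P'\in\mathcal W(Q):\ Q\in\mathcal F(P),\ P\in\mathcal G_j,\ \ell(P')\ge2^{-k}\big\}.$$

The cubes in each $\mathcal G_j$ are disjoint. Each $P^j\in\mathcal G_j$ has a chain of ancestors $P^i\in\mathcal G_i$, for $1\le i<j$, and

$$\ell(P^{i+1})\le\tfrac12\ell(P^i),\qquad E\cap2\Lambda B_{P^{i+1}}\subset P^i.\tag{5.1}$$

In particular, there are finitely many cubes in all. Our aim is to bound

$$\mathfrak m=\frac1{\sigma(P_0)}\sum_{j\ge1}\ \sum_{P\in\mathcal G_j}\sigma(P).$$

Let $\mathcal B$ be the family of cubes $Q\subset P_0$ with $\ell(Q)\ge2^{-k}$ that belong to none of the trees $\mathcal T(P)$, $P\in\bigcup\mathcal G_j$. Each of them occurs in the sum (4.2), either for $P_0$ or for a member of some $\mathcal F(P)$. Hence

$$\sum_{Q\in\mathcal B}\sigma(Q)\lesssim(1+\mathfrak m)\,\sigma(P_0).\tag{5.2}$$

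Put $F_0=P_0$ and $F_j=\bigcup_{P\in\mathcal G_j}O_P$. These sets decrease. For $X\in\Omega$, let $j(X)$ be the largest $j$ such that $X\in2B_P$ for some $P\in\mathcal G_j$. For $Q\in\mathbb D$, let $j(Q)$ be the largest $j$ such that $Q\subset P$ for some $P\in\mathcal G_j$. In both cases the value is $0$ if there is no such $j$. By Lemma 4.3 and (4.1),

$$\omega^X(F_j)\le\frac1{2N_0}\sum_{P\in\mathcal G_j}\omega^X(\Lambda B_P)\le\frac12\,\omega^X(F_{j-1})\qquad\text{for }j>j(X).\tag{5.3}$$

We also have, for every $K$,

$$|j(X)-j(Q)|\le C_K\qquad\text{for }X\in U_Q^K.\tag{5.4}$$

To verify this, let $l$ be large in terms of $K$. If $Q\subset P^j$ and $j>l$, then (5.1) gives $X\in2B_{P^{j-l}}$. Conversely, if $X\in2B_{P^j}$, then $\ell(Q)+\operatorname{dist}(Q,P^j)\lesssim_K\ell(P^j)$. For $j>l+1$ it follows that $\ell(Q)\le\ell(P^{j-l})$ and $Q\subset E\cap2B_{P^{j-l}}\subset P^{j-l-1}$.

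### 5.2. The test function

Let $\varphi_P$ be equal to $1$ on $B_P$ and to $0$ outside $2B_P$, with $0\le\varphi_P\le1$ and Lipschitz constant $\lesssim1/\ell(P)$. On $E$ define

$$f_j=\max_{P\in\mathcal G_j}\varphi_P,\qquad f=\sum_{j\ge1}f_j,$$

with $f_j=0$ when $\mathcal G_j$ is empty. Then $f$ is Lipschitz. Also, $f_j=1$ on the cubes of $\mathcal G_j$, and $f_j=0$ outside $F_{j-1}$. In particular, $f=0$ outside $P_0$, and the mean of $f$ on $P_0$ is at least $\mathfrak m$. Since $\sigma(E\setminus P_0)\ge\sigma(P_0)$,

$$\inf_c\int_E|f-c|^2d\sigma\ge\tfrac12\,\mathfrak m^2\sigma(P_0).\tag{5.5}$$

With respect to elliptic measure, on the other hand, $f$ has bounded mean oscillation.

**Lemma 5.6.** *For every $X\in\Omega$ one has $\int|f-j(X)|^2d\omega^X\lesssim1$. Moreover, $|f(x)-f(y)|\lesssim(2^k|x-y|)^{\alpha/2}$ for $x,y\in E$.*

*Proof.* Let $j=j(X)$. For integers $i\ge0$ we have $\{f>i\}\subset F_i$. So (5.3) gives $\omega^X\{f>j+i\}\le2^{-i}$.

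If $j\ge1$, let $X\in2B_{P^j}$. For $1\le i<j$ we have $f\ge i$ on $P^i$. By (5.1), $P^i$ contains the surface ball of center $x_{P^j}$ and radius $C_1\ell(P^{i+1})\ge2^{j-i-1}C_1\ell(P^j)$. By Lemma 2.4(a), $\omega^X\{f<i\}\lesssim2^{-\alpha(j-i)}$. These two tail estimates prove the first assertion.

Each $f_j$ has Lipschitz constant $\lesssim2^k$. Let $a$ and $b$ be the smallest and largest indices $j$ with $f_j(x)\ne f_j(y)$, and suppose that $b\ge a+2$. We may assume $f_b(x)>0$, so that $x\in2B_{P^b}$ for some $P^b\in\mathcal G_b$. Then $x\in P^{a+1}$ and $f_a(x)=1$, whence $y\notin P^a$. By (5.1),

$$|x-y|\gtrsim\ell(P^{a+1})\ge2^{b-a-1-k}.$$

Therefore $|f(x)-f(y)|\lesssim\big(1+\log^+(2^k|x-y|)\big)\min\{1,2^k|x-y|\}$, which implies the second assertion. ∎

**Lemma 5.7.** *The solution $u=u_f$ satisfies $\iint_\Omega|\nabla u|^2\delta\lesssim(1+\mathfrak m)\,\sigma(P_0)$.*

*Proof.* By Lemma 5.6 and (5.4),

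$$|u(X)-j(Q)|^2\le\int|f-j(Q)|^2d\omega^X\lesssim1\qquad\text{for }X\in U_Q^K,\tag{5.8}$$

where $K$ is the constant of Proposition 4.4. We split $\sum_{Q\in\mathbb D}e_Q(u)$ into four parts.

*Cubes in the trees.* If $P\in\mathcal G_j$ and $Q\in\mathcal T(P)$, then $j(Q)=j$. By (5.8), Proposition 4.4 applies, after division by a constant, to $u-j$ and $H(X)=\int|f-j|^2d\omega^X$. These cubes contribute $\lesssim\mathfrak m\,\sigma(P_0)$.

*Cubes in $\mathcal B$.* By (2.3), (5.8) and (5.2), they contribute $\lesssim(1+\mathfrak m)\sigma(P_0)$.

*Cubes $Q\subset P_0$ with $\ell(Q)<2^{-k}$.* The Hölder bound in Lemma 5.6 and Lemma 2.4(a), summed over dyadic annuli, give $|u(X)-f(x_Q)|\lesssim(2^k|X-x_Q|)^{\alpha/2}$. By (2.3), $e_Q(u)\lesssim(2^k\ell(Q))^\alpha\sigma(Q)$. The total is $\lesssim\sigma(P_0)$.

*Cubes $Q\not\subset P_0$.* Here $j(Q)=0$. For $X\in U_Q^{2K_0}$, (5.3) and (5.4) give

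$$0\le u(X)\le\sum_{j\ge0}\omega^X(F_j)\lesssim\omega^X(P_0).$$

Let $\ell_0=\ell(P_0)$ and $D_Q=\ell(Q)+\operatorname{dist}(Q,P_0)$. By Lemma 2.4(a),(b) and (2.3),

$$e_Q(u)\lesssim\sigma(Q)\Big(\frac{\ell(Q)}{D_Q}\Big)^{2\alpha}\min\Big\{1,\frac{\ell_0}{D_Q}\Big\}^{2n-2+2\alpha}.$$

For $i\ge0$, the cubes with $D_Q\approx2^i\ell_0$ contribute $\lesssim2^{-i(n-2+2\alpha)}\ell_0^n$, which is summable because $n\ge2$. A cube with $D_Q<\ell_0$ is disjoint from $P_0$. It has an ancestor $\widetilde Q$, also disjoint from $P_0$, with $\ell(\widetilde Q)\approx D_Q$ and $\ell(\widetilde Q)\le\ell_0$. The cubes with a given $\widetilde Q$ contribute $\lesssim\sigma(\widetilde Q)$, and $\sum\sigma(\widetilde Q)\lesssim\sigma(P_0)$ by (2.1). ∎

### 5.3. Proof of Theorem 1.8

Insert (5.5) and Lemma 5.7 into (1.9). We obtain

$$\mathfrak m^2\lesssim C_0(1+\mathfrak m).$$

Since $\mathfrak m$ is finite, $\mathfrak m\lesssim1+C_0$.

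Now let $v$ be any solution with $|v|\le1$. Apply Proposition 4.4 with $H\equiv1$ on each tree, and apply (2.3) and (5.2) on $\mathcal B$. This gives

$$\sum_{Q\subset P_0,\ \ell(Q)\ge2^{-k}}e_Q(v)\lesssim(1+\mathfrak m)\,\sigma(P_0)\lesssim(1+C_0)\,\sigma(P_0).$$

Letting $k\to\infty$, we conclude that CME holds. Part (a) now follows from Theorem 2.6(d), and part (b) from Theorem 2.6(f). ∎

## 6. Applications

### 6.1. Harmonic functions

*Proof of Theorem 1.6.* Theorem 1.7, with $\mathcal L=\Delta$, shows that (1) implies (2), and (2) contains (3). Since $|u|\le N_*u$ on $E$ and $\|Su\|_{L^2}^2\approx\iint|\nabla u|^2\delta$, (3) implies (4). If $f$ is Lipschitz with compact support, then $u_f$, extended by $f$ on $E$, belongs to $C_0(\mathbb R^{n+1})$. So (4) implies (1.9), and Theorem 1.8(a) gives (1). ∎

Combined with the $S<N$ bound of [HMM19], this shows that on every unbounded UR set

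$$\|N_*u\|_{L^p(E)}\approx\|Su\|_{L^p(E)},\qquad1<p<\infty,$$

for the functions in Theorem 1.6. The same holds for $u=\nabla^{l-1}w\in C_0(\mathbb R^{n+1})$, when $w$ solves off $E$ one of the real symmetric systems of order $2l$ treated in [HMM19].

### 6.2. Operators with bounded measurable coefficients

**Corollary 6.1.** *Let $\Omega$ be a bounded Lipschitz domain and $L$ a real elliptic operator in divergence form. Then $\omega\in A_\infty(\sigma)$ if and only if (1.2) holds with $p=2$. In that case (1.1) and (1.2) hold for all $0<p<\infty$.*

*Proof.* The "if" part is Theorem 1.8(b). The remaining assertions are in [DJK]; see [KKPT] for non-symmetric coefficients. ∎

**Remark 6.2.** Let $\Omega=\mathbb R^{n+1}_+$, and let $A$ be independent of the vertical variable. In this setting Auscher and Axelsson [AA] proved the $N<S$ estimate in $L^2$, and hence (1.9). For real $A$, Theorem 1.8(b) then gives $\omega\in A_\infty$. This is a new proof of the $A_\infty$ theorem of [HKMP]. It does not use Section 4.3.

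**Corollary 6.3.** *Let $\Omega$ be a 1-sided CAD. Suppose that $A$ is locally Lipschitz, that $\delta|\nabla A|$ is bounded, and that $|\nabla A|^2\delta\,dX$ is a Carleson measure. Then (1.9) holds if and only if $\Omega$ is a chord-arc domain.*

*Proof.* If (1.9) holds, then $\omega\in A_\infty(\sigma)$ by Theorem 1.8(b), and $\Omega$ is a CAD by [HMMTZ]. The converse is the $N<S$ estimate of [HMM19, Sections 5 and 7.1]. ∎

Thus, among 1-sided chord-arc domains, the class to which [HMM19] transfers the $N<S$ estimate cannot be enlarged.

**Remark 6.4.** In Theorem 1.8 one cannot allow an arbitrary operator and an arbitrary open set at the same time. Let $\Omega$ be the complement of a hyperplane. Take $A=\mathrm{Id}$ above it, and below it take coefficients whose elliptic measure is singular [CFK]. Then (1.9) holds because of the upper half-space alone, while CME fails in the lower one by Theorem 2.6(f).
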